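\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\g}{\mathfrak g}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ima}{Im}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{mainthm}[prop]{Main Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}

\title[Four-dimensional Hitchin spaces]{Four-dimensional Hitchin spaces for arbitrary reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complete moduli spaces of real dimension four of solutions of Hitchin's equations. The structure group is any reductive group, the curve has any genus, the poles may be tame or irregular, and orbifold points are allowed. Apart from the flat cotangent bundle of an elliptic curve, every such space has one of the eleven types conjectured by Boalch. For each type we describe the Hitchin fibration, the asymptotics of the metric and the character variety.
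\end{abstract}
\maketitle

\section{Introduction}

Moduli spaces of solutions of Hitchin's equations on punctured curves are hyperk\"ahler \cite{Hit,BB}. In one complex structure they parameterize meromorphic Higgs bundles, and in another they are (wild) character varieties. Very different choices of group, curve and poles can lead to the same space, so one would like to classify the spaces rather than the data.

We study this problem in the lowest dimension. Let $N$ be a complete moduli space of real dimension four for a complex reductive group $G$. We allow orbifold points, which are hard to avoid once $G\neq GL_n$, and we call $N$ a \emph{Hitchin space} (Definition~\ref{def:N}). The known examples are the cotangent bundles of elliptic curves and eleven families labeled
\begin{equation}\label{eq:list}
 E_8,\ E_7,\ E_6,\quad D_4,\ D_3,\ D_2,\ D_1,\ D_0,\quad A_2,\ A_1,\ A_0 .
\end{equation}
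The first three have realizations of ranks $6,4,3$ on the three-punctured sphere. The other eight come from the rank-$2$ Lax pairs of the Painlev\'e equations. Boalch conjectured that the list is complete \cite[Section~3.2]{Boa12}, and later put the question in the setting of arbitrary reductive groups, naming these spaces H3 surfaces \cite[Section~4.1]{Boa18}. We confirm the list.

\begin{mainthm}\label{thm:main}
A Hitchin space is either the flat cotangent bundle of an elliptic curve or has one of the types \eqref{eq:list}. In the latter case its Hitchin fibration is, after resolving rational double points, a rational elliptic surface with one additive fiber removed. Its metric is ALG or ALG$^*$, and its character variety is an affine del Pezzo surface of the corresponding type.
\end{mainthm}

The exact statements are in Section~\ref{sec:precise}. We do not treat the incomplete spaces that arise from non-semisimple residues, nor the de Rham algebraic structure.

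For $GL_n$ on $\PP^1$, the data with two-dimensional moduli have been enumerated up to middle convolution and Fourier transform, in the tame case by Kostov \cite{Kos} and in the unramified case by Hiroe and Oshima \cite{HO}. The standard spaces have been related to elliptic surfaces one family at a time, see \cite{Gro,ISS1,ISS2}. No comparable reduction procedure is known for general $G$. A notable example there is the $G_2$ character variety of Boalch and Paluba \cite{BP}, which is a Fricke cubic.

Our proof enumerates no data. The periods of the spectral curve generate periodic Hamiltonian flows on $N$. Together with completeness of the Ricci-flat metric, this produces a proper elliptic fibration over $\C$. A gradient estimate then forces the fibration to compactify to a rational or a product elliptic surface, and Kodaira's list of fibers gives \eqref{eq:list}. In particular, we do not assume that the Hitchin map is proper or that $N$ has finite topological type.

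\subsection{Gravitational instantons}

Complete hyperk\"ahler four-manifolds with square-integrable curvature were divided into six asymptotic classes by Sun and Zhang \cite{SZ}. Those of quadratic volume growth are called ALG and ALG$^*$. They were constructed by Hein \cite{Hein} and classified in \cite{CC,CV}, and their types are again \eqref{eq:list}. Boalch's modularity conjecture asserts that each of them is a Hitchin space. Cao \cite{Cao1,Cao2} has proved it for the ten types other than $D_4$; for $D_4$ see \cite{FMSW2}.

Our result is the converse. It was known for the standard realizations \cite{FMSW1,CL,Cao1,Cao2}, through an analysis of solutions with large Higgs field. Recent work relates the topology of a Ricci-flat four-manifold to its curvature energy, see \cite{Oz} and \cite[Theorem~A.1]{GI}. For smooth $N$, this offers another route to the asymptotics once the topology has been determined by Theorem~\ref{thm:dol}. We use instead a direct estimate for the Monge--Amp\`ere equation. It applies to orbifolds and shows that the metric approaches a semi-flat one faster than any power of the distance.

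\subsection{Character varieties}

The character varieties of the standard realizations are the Painlev\'e cubics \cite{vdPS} and complements of nodal anticanonical curves in del Pezzo surfaces \cite{EOR}. We show that \emph{any} affine surface biholomorphic to a Hitchin space of one of the eleven types has one of these forms. The statement thus applies whenever the nonabelian Hodge and Riemann--Hilbert correspondences identify $N$ with an affine character variety; for these correspondences see \cite{BB,Boa18,HS}.

\medskip

Section~\ref{sec:precise} contains the statements and Section~\ref{sec:prep} the background. We construct the elliptic fibration in Section~\ref{sec:fib} and compactify it in Section~\ref{sec:infty}. Section~\ref{sec:metric} deals with the metric and Section~\ref{sec:affine} with the affine models.

\section{Precise forms of the Main Theorem}\label{sec:precise}

Throughout, $N$ is a Hitchin space and $I$ is the complex structure in which it parameterizes Higgs bundles. The K\"ahler form and the holomorphic symplectic form for $I$ are $\omega$ and $\Omega$. The singular points of $(N,I)$ are rational double points, and $\tilde N$ denotes the minimal resolution.

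\subsection{The Hitchin fibration and the metric}

\begin{thm}\label{thm:dol}
The Hitchin map factors through a proper holomorphic function $u\colon N\to\C$ with connected fibers, and one of the following holds.
\begin{enumerate}
\item $N$ is the product of $\C$ and an elliptic curve, and $u$ is the projection.
\item $\tilde N$ is biholomorphic over $\C$ to $X\setminus D$, where $X\to\PP^1$ is a rational elliptic surface with a section and the fiber $D$ at infinity is listed in Table~\ref{tab}. The form $\Omega$ is meromorphic on $X$ with divisor $-D$.
\end{enumerate}
\end{thm}

In case (2), the \emph{type} of $N$ and the number $\beta$ are read off from Table~\ref{tab}.

\begin{table}[htb]
\begin{center}
\begin{tabular}{c|c|c|c|l|l}
type & $D$ & $e(D)$ & $\beta$ & cycle $(b_1,\dots,b_k)$ & affine model\\ \hline
$E_8$ & $II$ & $2$ & $1/6$ & $(1,3)$ & nodal, degree $1$\\
$E_7$ & $III$ & $3$ & $1/4$ & $(1,2)$ & nodal, degree $2$\\
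$E_6$ & $IV$ & $4$ & $1/3$ & $(1,1)$ & nodal, degree $3$\\
$D_{4-\nu}$ & $I_\nu^*$ & $6+\nu$ & $1/2$ & $(1,1,1,2^{\nu})$ & triangle $(\nu,0,0)$\\
$A_2$ & $IV^*$ & $8$ & $2/3$ & $(1,2,1,2,1)$ & triangle $(1,1,0)$\\
$A_1$ & $III^*$ & $9$ & $3/4$ & $(1,2,1,2,1,2)$ & triangle $(1,1,1)$\\
$A_0$ & $II^*$ & $10$ & $5/6$ & $(1,2,1,2,1,2,2)$ & triangle $(1,1,2)$
\end{tabular}
\end{center}
\caption{The eleven types. Here $0\le\nu\le4$, the symbol $2^\nu$ stands for $\nu$ entries equal to $2$, and $e$ is the Euler number.}\label{tab}
\end{table}

\begin{thm}\label{thm:metric}
In case (1) the metric is flat. In case (2) there is a semi-flat K\"ahler form $\omega_0$ on the end of $N$ such that
\[
 |\nabla^k(\omega-\omega_0)|_{\omega_0}=O\big(\exp(-|u|^{\beta'})\big)
 \qquad\text{for all }k\ge0,\ 0<\beta'<\beta .
\]
In particular, $N$ is ALG$^*$ if $D=I_\nu^*$ with $\nu>0$, and ALG with cone angle $2\pi\beta$ otherwise.
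\end{thm}

By \cite[Theorem~1.1]{Cao1} and \cite[Theorem~1.1]{Cao2}, every smooth ALG or ALG$^*$ gravitational instanton of type other than $D_4$ is a moduli space of the kind described next. Thus new structure groups give no new metrics of these types.

\begin{cor}
A smooth non-flat Hitchin space of type other than $D_4$ is isometric, up to scale, to a moduli space of parabolic or irregular Higgs vector bundles on $\PP^1$. The rank is $6,4,3$ for the types $E_8,E_7,E_6$, and $2$ otherwise.
\end{cor}

\subsection{The character variety}

We explain the last column of Table~\ref{tab}. All del Pezzo surfaces may have rational double points. \emph{Nodal, degree $d$} means the complement of an irreducible nodal anticanonical curve, lying in the smooth locus, in a del Pezzo surface of degree $d$. \emph{Triangle $(k_1,k_2,k_3)$} means the complement of a triangle of lines in a cubic surface which has an $A_{k_i}$ point at the $i$-th vertex, a smooth point if $k_i=0$.

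\begin{thm}\label{thm:betti}
Suppose that $N$ is in case (2). Let $S$ be a normal affine surface biholomorphic to $N$ with one of the complex structures of its hyperk\"ahler family. Then $S$ is isomorphic, as an algebraic variety, to an affine model of the type of $N$.
\end{thm}

\section{Background material}\label{sec:prep}

\subsection{Hitchin spaces}

Let $G\subset GL_n(\C)$ be the complexification of a compact subgroup $G_c\subset U(n)$, not necessarily connected. Every complex reductive group has this form. Let $\pr\colon\mathfrak{gl}_n\to\g$ be the projection to the Lie algebra of $G$ that is orthogonal for the trace form. It is $G$-equivariant.

Fix a compact Riemann surface $C$, a finite set $P\subset C$, and a principal $G_c$-bundle on $C^\circ=C\setminus P$, with associated Hermitian vector bundle $E$. A \emph{configuration} $(\db_A,\theta)$ consists of a $G_c$-connection $A$ and a $(1,0)$-form $\theta$ with values in the complex adjoint bundle. Hitchin's equations are
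\begin{equation}\label{eq:hit}
 \db_A\theta=0,\qquad F_A+[\theta,\theta^*]=0 .
\end{equation}
A choice of irregular types, weights and residues at $P$ determines an affine space of configurations and a gauge group $\mathcal G$, with complexification $\mathcal G^\C$. On compact subsets of $C^\circ$ they are subject only to Sobolev regularity. Ramified irregular types are included by taking invariant objects on a Galois cover.

The space of configurations is modeled on a space $\mathcal T$ of square-integrable pairs $(a,\phi)$ of types $(0,1)$ and $(1,0)$. It carries the $L^2$ metric and the structures
\[
 I(a,\phi)=(ia,i\phi),\qquad J(a,\phi)=(i\phi^*,-ia^*),\qquad K=IJ .
\]
Up to a constant factor,
\[
 \Omega\big((a,\phi),(a',\phi')\big)=\int_{C^\circ}\tr(a\wedge\phi'-a'\wedge\phi).
\]
Equations \eqref{eq:hit} say that the hyperk\"ahler moment map $\mu$ of $\mathcal G$ vanishes.

\begin{defn}\label{def:N}
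A \emph{Hitchin space} is a connected complete hyperk\"ahler orbifold $N$ of real dimension four which, outside a discrete set, is a connected component $N^\circ$ of the regular part of the hyperk\"ahler quotient $\mu^{-1}(0)/\mathcal G$.
\end{defn}

We use only the following standard features of the quotient.
\begin{enumerate}
\item[(H1)] At a solution representing $x\in N^\circ$, let $V$ be the tangent space of the gauge orbit. There is an orthogonal splitting
\[
 \mathcal T=T_xN\oplus V\oplus IV\oplus JV\oplus KV,
\]
depending smoothly on the solution, and paths in $N^\circ$ have horizontal lifts. The kernel of $d\mu$ is $T_xN\oplus V$. The kernel of the linearization of $\db_A\theta=0$ is $T_xN\oplus V\oplus IV$.
\item[(H2)] Solutions in the same $\mathcal G^\C$-orbit lie in the same $\mathcal G$-orbit.
\item[(H3)] The characteristic polynomial of $\theta$ is meromorphic at $P$. The polar parts of the Puiseux expansions of the eigenvalues, residues included, are fixed by the boundary conditions.
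\end{enumerate}

For $GL_n$ these are part of the construction in \cite{BB}. By \cite[Theorem~5.4]{BB}, the quotient is complete when the residues are semisimple and there are no reducible solutions. For other groups see \cite{Boa18,HS}. Property (H1) is inherited from $GL_n$, because the linear operators involved preserve $\g$ and $\g^\perp$. Property (H2) is the uniqueness of the harmonic metric, and (H3) concerns only $E$.

\subsection{The Hitchin map}

Put $h_k=\tr\theta^k$ and $h=(h_1,\dots,h_n)$. By (H3), $h$ takes values in a finite-dimensional space of meromorphic differentials, on which we fix a Hermitian norm. It is holomorphic on $N^\circ$ and extends to $N$ by normality. With $p=n!$, set
\[
 m=\Big(1+\sum_k\|h_k\|^{2p/k}\Big)^{1/2p}.
\]
The symbols $\lesssim$ and $\asymp$ hide constants independent of the point of $N$, and $c$ denotes a positive constant of this kind, which may change from line to line.

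We need Simpson's estimate in the form of \cite[Proposition~2.1]{Moc}: if a rank-$n$ solution on the unit disc has $\theta=\Theta\,dz$, and the eigenvalues of $\Theta$ are bounded by $\lambda$, then
\begin{equation}\label{eq:simpson}
 |\Theta(0)|\le c_n(1+\lambda).
\end{equation}
Hence $|\theta|\lesssim m$ on a fixed disc $U\Subset C^\circ$. We have $dh_k(a,\phi)=k\tr(\theta^{k-1}\phi)$, and the $L^1$ norm on $U$ is a norm on the target of $h_k$. Therefore
\begin{equation}\label{eq:grad}
 |dh_k|\lesssim m^{k-1},\qquad |dm|\lesssim1 .
\end{equation}
In particular, $h$ has polynomial growth on $N$.

\subsection{Ricci-flat orbifolds}

The Laplacian comparison $\Delta d^2\le8$ for the distance $d$ from a point, and the Cheeger--Gromoll splitting theorem, hold on complete Ricci-flat four-orbifolds \cite{BZ}. So does the Cheng--Yau estimate \cite{CY}, whose proof uses only this comparison and Bochner's formula. It says that a positive harmonic function $f$ on a ball of radius $r$ satisfies $|df|\le cf/r$ at the center. In particular, bounded harmonic functions are constant.

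\subsection{Elliptic fibrations}

We refer to \cite[Chapter~V]{BHPV} for Kodaira's theory. Consider a relatively minimal elliptic fibration without multiple fibers over a disc with coordinate $t$, and a nowhere vanishing holomorphic $2$-form, written $dt\wedge dv$ along the smooth fibers $F_t$. Let $e$ be the Euler number of the central fiber and $b\ge0$ the order of the pole of $j$ at $0$. Put $\delta=1$ if $b>0$ and $\delta=0$ otherwise. Then
\begin{equation}\label{eq:hodge}
 \int_{F_t}i\,dv\wedge d\bar v\asymp|t|^{-(e-b)/6}\,\big|\log|t|\big|^{\delta}\qquad(t\to0).
\end{equation}
Indeed, the minimal discriminant vanishes to order $e$, and its absolute value times the sixth power of the integral is a constant multiple of $|\eta(\tau)|^{24}(\Ima\tau)^6$. We have $e-b=0$ for the fibers $I_b$, $b\ge0$, and $2\le e-b\le10$ for all others.

\section{The Hitchin fibration}\label{sec:fib}

In this section we prove the first assertion of Theorem~\ref{thm:dol}.

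\begin{prop}\label{prop:proper}
There are a proper surjective holomorphic map $u\colon N\to\C$ with connected fibers and a non-constant entire map $H$ such that $h=H\circ u$.
\end{prop}

\subsection{The Hitchin map is not constant}

Without poles, the next lemma reflects the isotropy of the Hitchin fibers, due to Laumon \cite{Lau} for the nilpotent cone of $GL_n$. We give an analytic proof which is insensitive to the poles.

\begin{lem}\label{lem:nonconst}
The map $h$ is not constant.
\end{lem}

\begin{proof}
Suppose that it is. The eigenvalues $\zeta_1,\dots,\zeta_n$ of $\theta$ are then independent of $x\in N^\circ$. Consider
\[
 f(x)=\int_{C^\circ}\Big(|\theta|^2-\sum_j|\zeta_j|^2\Big),
\]
whose integrand is non-negative.

\emph{Step 1: $f$ is bounded.} Pull everything back to a finite cover $\hat C\to C$ on which the $\zeta_j$ are single-valued, and give $K_{\hat C}$ a smooth metric. Put $p_l=\prod_{j\le l}(\theta-\zeta_j)$. Let $E_l$ and $E_l'$ be the subbundles generically equal to the image and the kernel of $p_l$, and let $\pi_l$ be the orthogonal projection onto $E_l$. We have $E_0=E$, $E_n=0$ and $(\theta-\zeta_{l+1})E_l\subset E_{l+1}\otimes K_{\hat C}$. So $\theta$ is block triangular with scalar diagonal blocks, and
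\[
 |\theta|^2-\sum_j|\zeta_j|^2\le\sum_l|[\theta,\pi_l]|^2 .
\]
Suppose that $E_l$ has rank $r>0$. Then $\sigma=\Lambda^rp_l$ is a non-zero holomorphic section of $\mathrm{Hom}(\det(E/E_l'),\det E_l)\otimes K_{\hat C}^{lr}$ away from the punctures. By \eqref{eq:hit}, the determinant of a $\theta$-invariant holomorphic subbundle with projection $\pi$ has curvature $-|\db_A\pi|^2-|[\theta,\pi]|^2$ \cite[Lemma~3.2]{Sim}. Applying this to $E_l$ and $E_l'$ gives
\[
 i\partial\db\log|\sigma|^2\ge\big(c\,|[\theta,\pi_l]|^2-c'\big)\,d\mathrm{vol}_{\hat C}.
\]
Near a puncture $z=0$, the estimate \eqref{eq:simpson} on discs of radius $|z|/2$ gives $\log|\sigma|\lesssim\log(1/|z|)$. After adding a fixed function with logarithmic singularities, $\log|\sigma|^2$ therefore extends to a quasi-subharmonic function on $\hat C$. Integrating over $\hat C$ shows that $\int|[\theta,\pi_l]|^2\lesssim1$.

\emph{Step 2: $\Delta f=4$.} Let $v\in T_xN$ be a unit vector. For $q\in\{1,I,J,K\}$, let $\gamma_q$ be the horizontal lift, through a fixed solution, of the geodesic with initial vector $qv$. The acceleration $\ddot\gamma_q(0)$ has no component in $T_xN$. It has none in $V$ either: differentiate the horizontality condition, and use that the linear part of an infinitesimal gauge transformation is skew. By (H1), $\ddot\gamma_q(0)$ is thus determined linearly by
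\[
 d\mu(\ddot\gamma_q(0))=-2\mu_2(qv),
\]
where $\mu_2$ is the quadratic part of $\mu$. Replacing $v$ by $Iv$ preserves the $I$-component of $\mu_2(v)$ and changes the signs of the other two, and similarly for $J$ and $K$. Hence $\sum_q\mu_2(qv)=0$, and $\sum_q\ddot\gamma_q(0)=0$.

Define $f_\chi$ like $f$, with a cut-off function $0\le\chi\le1$ of compact support in $C^\circ$ under the integral. If $\phi_q$ is the second component of $qv$, we obtain
\[
 \Delta f_\chi(x)=2\sum_q\int\chi|\phi_q|^2=4\int\chi|v|^2 .
\]
Let $\chi$ increase to $1$. Dominated convergence gives $\Delta f=4$ on $N^\circ$ in the sense of distributions. As $f$ is bounded, the equation extends to $N$.

Now $f-d^2/4$ attains a maximum on $N$, while its Laplacian is at least $2$ in the barrier sense. This is a contradiction.
\end{proof}

\subsection{Periodic flows}

Every linear functional of $h_k$ can be written as $\int\nu\tr\theta^k$, with $\nu$ a smooth tensor of compact support in $C^\circ$. Its differential is $\Omega((a,0),\cdot)$, where $a=k\nu\pr(\theta^{k-1})$. Since $[a,\theta]=0$, the pair $(a,0)$ lies in $T_xN\oplus V\oplus IV$, and $V\oplus IV$ is $\Omega$-orthogonal to this space. The Hamiltonian vector field on $N^\circ$ is therefore the $T_xN$-component of $(a,0)$. As $\Omega((a,0),(a',0))=0$, the components of $h$ Poisson commute, and $dh$ has rank at most one.

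By Lemma~\ref{lem:nonconst} we can fix a linear functional $u_0$ of $h$ which is not constant on $N$. Its Hamiltonian vector field $W$ preserves $h$. By \eqref{eq:grad} it is bounded on each fiber of $h$, so it generates an action of $\C$ on $N$. The next lemma rests on the familiar role of the periods of the spectral curve as action variables.

\begin{lem}\label{lem:compact}
Let $t\mapsto x(t)$ be a holomorphic map from a disc $\mathbb D$ to $N$ along which $u_0$ is not constant. For $t$ outside a discrete subset of $\mathbb D$, the connected component of the fiber of $u_0$ through $x(t)$ is compact.
\end{lem}

\begin{proof}
Take the square-free part of the characteristic polynomial over $C\times\mathbb D$. Let $\mathcal R\subset C\times\mathbb D$ be the union of $P\times\mathbb D$ and the zero set of its discriminant. After removing a discrete set of parameters, $\mathcal R$ is an unramified cover of the parameter space, $x(t)\in N^\circ$, and $du_0/dt\neq0$. Fix such a $t$. Let $\pi\colon\Sigma\to C$ be the compact normalization of the reduced spectral curve of $x(t)$. It carries the eigenvalue $1$-form $\zeta$, whose multiplicity $\ell$ is constant on each component.

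\emph{Step 1: the derivative $\dot\zeta=\partial\zeta/\partial t$ is a non-zero holomorphic $1$-form on $\Sigma$.} Here we differentiate at a fixed point of $C$. Near a branch $z=z_0(t)$ of $\mathcal R$ in $C^\circ$ we have $\zeta=\xi(y,t)\,dz$, where $y^r=z-z_0(t)$ and $\xi$ is holomorphic. Then
\[
 \dot\zeta=\big(ry^{r-1}\partial_t\xi-z_0'\,\partial_y\xi\big)\,dy
\]
is holomorphic. Over $P$ the polar part of $\zeta$ is constant by (H3), so $\dot\zeta$ is holomorphic there too. It is not identically zero because $dh/dt\neq0$.

\emph{Step 2: the Hamiltonian of a period.} Let $\gamma\subset\Sigma$ be a simple closed curve avoiding the points over $\mathcal R$. Choose a smooth map $\psi\colon\Sigma\to\R/\Z$ which vanishes outside a thin annulus about $\gamma$ and increases by $1$ across it. Consider a Higgs field with characteristic polynomial close to that of $x(t)$, and a point $y$ of the annulus. Let $\Pi(y)$ be the spectral projector of $\theta$ at $\pi(y)$ for the cluster of $\ell$ eigenvalues near $\zeta(y)$. Then
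\[
 u_\gamma=\int_\Sigma\db\psi\wedge\tr(\Pi\theta)
\]
is a holomorphic function of $h$ near $h(x(t))$, and $du_\gamma/dt=\pm\ell\oint_\gamma\dot\zeta$. Since $dh$ has rank one, at $x(t)$ we have
\[
 du_\gamma=c_\gamma\,du_0,\qquad c_\gamma=\pm\frac{\ell}{du_0/dt}\oint_\gamma\dot\zeta .
\]
The flow of $W$ preserves both functions. So along the entire orbit of $x(t)$, the Hamiltonian vector field of $u_\gamma$ is $c_\gamma W$.

The variation of $\tr(\Pi\theta)$ is $\tr(\Pi\phi)$. As above, this vector field is therefore the $T_xN$-component of $(a_\gamma,0)$, where
\[
 a_\gamma=\pi_*\big(\db\psi\cdot\pr\Pi\big)
\]
and $\pi_*$ is the sum over the sheets.

\emph{Step 3: the flow of $u_\gamma$ is periodic.} At a point of $C^\circ$, choose a maximal torus of $G$ whose Lie algebra $\mathfrak t$ contains the semisimple part of $\theta$. The projectors $\Pi$ commute with this torus, so all the $\pr\Pi$ lie in $\mathfrak t$. For an integral cocharacter $\lambda\in\mathfrak t$ we have $\tr(\lambda\pr\Pi)=\tr(\lambda\Pi)\in\Z$. If $k_0$ is the discriminant of the trace form on the cocharacter lattice, it follows that $k_0\pr\Pi$ is an integral cocharacter. Consequently
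\[
 g=\exp\big(2\pi ik_0\,\pi_*(\psi\pr\Pi)\big)
\]
is a well-defined complex gauge transformation, equal to the identity near $P$. It commutes with $\theta$. The $\pr\Pi$ are holomorphic and commute with each other, so $g^{-1}\db_Ag=2\pi ik_0a_\gamma$.

Assume first that the orbit of $x(t)$ stays in $N^\circ$. This excludes only countably many $t$, because $u_0(N\setminus N^\circ)$ is countable. Lift a flow line of $u_\gamma$ horizontally. Its velocity differs from $(a_\gamma,0)$ by an element of $V\oplus IV$, which we remove by integrating it to a path in $\mathcal G^\C$. The form $a_\gamma$ depends only on $\theta$, and does so equivariantly. Hence the point reached at complex time $\tau$ is $\mathcal G^\C$-equivalent to $(\db_A+\tau a_\gamma,\theta)$. For $\tau=2\pi ik_0$ this is the transform of the initial solution by $g$. By (H2), the flow of $W$ for time $2\pi ik_0c_\gamma$ fixes $x(t)$. By continuity the same holds for the excluded values of $t$.

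The periods of a non-zero holomorphic $1$-form span $\C$ over $\R$. Thus the stabilizer of $x(t)$ in $\C$ contains a lattice, and the orbit is compact. Since $du_0\neq0$ along the orbit, it is also open in its fiber.
\end{proof}

\subsection{Properness}

\begin{proof}[Proof of Proposition~\ref{prop:proper}]
The function $u_0$ is not constant, so it is unbounded. We claim that $N$ has one end. Otherwise $N=\R\times N'$ with $N'$ compact, by the splitting theorem. Harmonic functions of polynomial growth on such a cylinder depend only on the first factor. This is impossible for the open map $u_0$.

A compact connected component of a fiber of $u_0$ has a neighborhood mapping properly onto a disc. By Stein factorization, the union $\mathcal U$ of all such components is open, and they are the fibers of a proper holomorphic map $u\colon\mathcal U\to B$ onto a Riemann surface.

Suppose that some fiber, say $\{u_0=0\}$ after subtracting a constant, has a non-compact component $F$. Choose a disc through a point of $F\cap N^\circ$ with $u_0(x(t))=t^r$. By Lemma~\ref{lem:compact}, there is $\varepsilon>0$ with $x(t)\in\mathcal U$ for $0<|t|\le\varepsilon$. Let $U'$ be the union of the fibers of $u$ through the points $x(t)$, $0<|t|<\varepsilon$. Since $u$ is open and proper, $U'$ is open and closed in $\{0<|u_0|<\varepsilon^r\}$.

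Let $U$ be the component of $\{|u_0|<\varepsilon^r\}$ containing $F$. The set $U\setminus\{u_0=0\}$ is connected and meets $U'$, so it lies in $U'$. The boundary of $U$ is therefore contained in the union of the fibers through the points $x(t)$, $|t|=\varepsilon$, which is compact. Both $U$ and its complement are unbounded, so $N$ has at least two ends. This contradiction shows that $\mathcal U=N$.

If $B$ were covered by the disc, a covering space of $N$ would carry a non-constant bounded holomorphic function. As $B$ is non-compact and has one end, $B\cong\C$. Finally, $h$ is constant on the compact connected fibers of $u$.
\end{proof}

\section{The fiber at infinity}\label{sec:infty}

The form $\Omega$ trivializes the canonical bundle of $\tilde N$. By adjunction, $u\colon\tilde N\to\C$ is a relatively minimal elliptic fibration. It has no multiple fibers, since the reduction of a multiple fiber has trivial dualizing sheaf and non-trivial normal bundle.

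Write $\Omega=du\wedge dv$, with $v$ a flat coordinate on the smooth fibers $F_u$. Put
\[
 \rho(u)=\int_{F_u}i\,dv\wedge d\bar v,\qquad \alpha=\int_{F_u}\omega .
\]
The area $\alpha$ is independent of $u$. Multiply $\Omega$ by a constant so that $\omega=i\sum g_{j\bar k}\,dz_j\wedge d\bar z_k$ has $\det(g_{j\bar k})=1$ in the coordinates $(u,v)$. Then $g_{v\bar v}=g^{u\bar u}=|du|^2$, that is,
\begin{equation}\label{eq:key}
 \omega|_{F_u}=|du|^2\,i\,dv\wedge d\bar v,\qquad
 \alpha=\int_{F_u}|du|^2\,i\,dv\wedge d\bar v .
\end{equation}
Since $u$ is proper, $\log|u|$ is positive and harmonic on the unit ball about any point where $|u|$ is large. The Cheng--Yau estimate and \eqref{eq:key} give, for large $|u|$,
\begin{equation}\label{eq:lower}
 |du|\lesssim|u|\log|u|,\qquad \rho(u)\gtrsim\big(|u|\log|u|\big)^{-2}.
\end{equation}

\begin{lem}\label{lem:finite}
There is a relatively minimal elliptic surface $X\to\PP^1$ with a section such that $\tilde N$ is biholomorphic over $\C$ to the complement of the fiber $D$ at infinity.
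\end{lem}

\begin{proof}
Near a regular value, $\rho$ is the product of $\Ima\tau$ and the squared modulus of a holomorphic unit. Thus $-i\partial\db\log\rho$ is a positive multiple of the pull-back of the hyperbolic area form by the period map $\tau$. By \eqref{eq:hodge}, $-\log\rho$ extends to a subharmonic function on $\C$. Its Riesz measure has an atom, of mass bounded below, at each fiber not of type $I_b$.

By \eqref{eq:lower}, $-\log\rho\lesssim\log|u|$ at infinity, so the total mass is finite. Hence there are finitely many fibers not of type $I_b$, and $j\colon\C\to\PP^1$ has finite hyperbolic area. A transcendental meromorphic function takes almost every value infinitely often, so $j$ is rational. It follows that there are finitely many singular fibers.

By Kodaira's construction there is an $X$ with the same functional and homological invariants as $\tilde N$. As $\tilde N$ has no multiple fibers, it is a twist of $X\setminus D$ by a class in $H^1(\C,\mathcal S)$, where $\mathcal S$ is the sheaf of holomorphic sections. Up to a skyscraper quotient, $\mathcal S$ is the quotient of the coherent sheaf $R^1u_*\mathcal O$ by $R^1u_*\Z$. The first has no $H^1$ on $\C$. The second has no $H^2$, since $\C$ retracts onto a finite tree through the singular values. So the twist is trivial.
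\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dol}]
Let $\chi=\chi(\mathcal O_X)\ge0$. By the canonical bundle formula there is a meromorphic $2$-form $\Omega_0$ on $X$ with divisor $(\chi-2)D$. We have $\Omega=\Omega_0/f(u)$ for an entire function $f$ without zeros. Let $e,b,\delta$ be the invariants of $D$. From \eqref{eq:hodge} with $t=1/u$ we get
\begin{equation}\label{eq:rho}
 |f(u)|^2\rho(u)\asymp|u|^{2\beta-2}(\log|u|)^\delta,\qquad \beta=1-\chi+\frac{e-b}{12}.
\end{equation}
By \eqref{eq:lower}, $f$ has polynomial growth, so it is constant. Comparing once more with \eqref{eq:lower} gives $\beta\ge0$. Since $e-b\le10$, we conclude that $\chi\le1$.

If $\chi=0$, there are no singular fibers, $X$ is a product and $\beta=1$. This is case (1).

If $\chi=1$, then $X$ is rational and $\Omega$ has divisor $-D$. Suppose that $D=I_b$ with $b\ge0$, so that $\beta=0$. The function $m$ depends only on $u$, and $|\partial m/\partial u|^2|du|^2\lesssim1$ by \eqref{eq:grad}. Integrating over $F_u$ and using \eqref{eq:key} and \eqref{eq:rho}, we find
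\[
 |\partial m/\partial u|\lesssim\rho^{1/2}\lesssim|u|^{-1}(\log|u|)^{1/2}.
\]
So $m\lesssim(\log|u|)^{3/2}$, and the entire map $H$ is constant. This contradicts Proposition~\ref{prop:proper}.

A fiber of a rational elliptic surface has at most nine components. The remaining possibilities for $D$ are therefore those of Table~\ref{tab}, and $\beta=(e-b)/12$ has the listed value.
\end{proof}

\section{The metric near the fiber at infinity}\label{sec:metric}

Here we prove Theorem~\ref{thm:metric}. In case (2) let $N'=\{|u|>R\}$, with $R$ so large that all its fibers are smooth. In case (1) let $N'=N$ and $\beta=1$. We write $s=\log|u|$, and all estimates are for large $s$.

\subsection{The semi-flat form}

A holomorphic section of $N'$ determines local real coordinates on the fibers by $v=x_1\tau_1(u)+x_2\tau_2(u)$, where $\tau_1,\tau_2$ is an oriented basis of periods. The associated \emph{semi-flat form} is
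\begin{equation}\label{eq:sf}
 \omega_0=\frac{\rho}{\alpha}\,i\,du\wedge d\bar u+\alpha\,dx_1\wedge dx_2 .
\end{equation}
Both summands are closed semi-positive $(1,1)$-forms, and $\omega_0^2=\omega^2$. Different sections give forms related by a fiberwise translation. In case (2), $\omega_0$ is ALG with cone angle $2\pi\beta$ if $D$ has finite monodromy, and ALG$^*$ otherwise; see \cite{Hein}, \cite[Section~4]{CC} and \cite[Section~2.2]{CV}.

\begin{lem}\label{lem:ddbar}
The section can be chosen so that $\omega=\omega_0+i\partial\db\varphi$ on $N'$, with
\[
 \int_{F_u}\varphi\,(\omega+\omega_0)=0\qquad\text{for all }u .
\]
\end{lem}

\begin{proof}
We follow \cite[Lemma~4.3]{GW}. In case (2) the monodromy around $D$ does not have the eigenvalue $1$. So in both cases $H^2(N',\R)$ is detected by a fiber, and $\omega-\omega_0=d(\xi+\bar\xi)$ for a $\db$-closed $(0,1)$-form $\xi$. The base is Stein, so the class of $\xi$ in $H^1(N',\mathcal O)$ is determined by the holomorphic function $\int_{F_u}\xi\wedge dv$. Translating the section by a holomorphic vertical field $\sigma(u)\partial_v$ changes this function by $\pm\alpha\sigma$. We can thus make the class vanish, which gives $\varphi$.

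Put $\hat\omega=\omega+\omega_0$. Since $\omega^2=\omega_0^2$,
\begin{equation}\label{eq:linear}
 i\partial\db\varphi\wedge\hat\omega=0 .
\end{equation}
Hence $\int_{F_u}\varphi\,\hat\omega$ is a harmonic function of $u$. Divide it by $2\alpha$ and subtract it from $\varphi$.
\end{proof}

\subsection{Decay of the potential}

The following estimate does not assume that $\omega$ and $\omega_0$ are uniformly equivalent. For a related Liouville theorem under that assumption, see \cite{HeinL}.

\begin{lem}\label{lem:decay}
The function $q(u)=\int_{F_u}\varphi^2\,\hat\omega$ is subharmonic. Both $q(u)$ and $\sup_{F_u}|\varphi|$ are $O(\exp(-|u|^{\beta'}))$ for every $0<\beta'<\beta$.
\end{lem}

\begin{proof}
Give $F=F_u$ the flat metric $\omega_0|_F$. It has area $\alpha$. Since $j$ is rational, its modulus in the standard fundamental domain satisfies $\Ima\tau\lesssim s$. Consequently its first non-zero eigenvalue is $\gtrsim1/s$, its injectivity radius is $\gtrsim s^{-1/2}$, and its Green function is $O(s+|\log d(x,y)|)$.

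Write $\omega|_F=Q\,\omega_0|_F$. The function $Q$ is positive with mean $1$, and $Q\le e^{cs}$ by \eqref{eq:key}, \eqref{eq:lower} and \eqref{eq:rho}. Let $\psi$ be $\varphi|_F$ minus its mean for the flat metric. Then $i\partial\db\psi=(Q-1)\omega_0$ on $F$. Split Green's formula for $\psi$ at the distance $e^{-cs}$. On the far part use the mass of $Q$, and on the near part its supremum. This yields
\begin{equation}\label{eq:osc}
 \sup_F|\psi|\lesssim s .
\end{equation}

The mean of $\varphi$ for $\hat\omega|_F$ is zero, so $q\le\int_F\psi^2\hat\omega\lesssim s^2$. Put $\mathcal E(u)=\int_Fi\partial\psi\wedge\db\psi$. On $F$ we have $\hat\omega=2\omega_0+i\partial\db\psi$. Integration by parts, the eigenvalue bound and \eqref{eq:osc} give
\begin{equation}\label{eq:poinc}
 q\le2\int_F\psi^2\omega_0-2\int_F\psi\,i\partial\psi\wedge\db\psi\lesssim s\,\mathcal E .
\end{equation}
On the other hand, integrating along the fibers and using \eqref{eq:linear} and \eqref{eq:sf},
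\[
 i\partial\db q=2u_*\big(i\partial\varphi\wedge\db\varphi\wedge\hat\omega\big)
 \ge\frac{2\rho}{\alpha}\,\mathcal E\;i\,du\wedge d\bar u .
\]
So $q$ is subharmonic. By \eqref{eq:poinc} and \eqref{eq:rho}, its Laplacian in the coordinate $\log u$ is at least $c\,e^{2\beta s}s^{-1}q$.

On a square $|x|,|y|\le1$ in this coordinate we thus have $\Delta q\ge\lambda^2q$, where $\lambda\asymp e^{\beta s}s^{-1/2}$ and $s$ is taken at the center. The function $\cosh\lambda x+\cosh\lambda y$ satisfies the corresponding equation and is at least $\cosh\lambda$ on the boundary. By the maximum principle, $q\lesssim s^2/\cosh\lambda$ at the center. This proves the bound on $q$.

Finally, the mean value estimate on a disc in $F$, of radius $r$ below the injectivity radius, gives
\[
 \sup_F|\varphi|\lesssim r^{-1}q^{1/2}+r^2e^{cs}.
\]
Take $r=\exp(-|u|^{\beta''})$ with $\beta'<\beta''<\beta$, and use the bound on $q$ with an exponent between $\beta''$ and $\beta$.
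\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
In case (1), $q$ is non-negative and subharmonic on $\C$ and tends to zero at infinity. So $\varphi=0$, and $\omega=\omega_0$ is flat.

In case (2), consider a point over $u_1$. Translation by a local section with constant $x_1,x_2$ preserves $\omega_0$, so we may assume that $v=0$ at the point. On the universal cover of the fibers use the coordinates
\[
 (\rho(u_1)/\alpha)^{1/2}(u-u_1),\qquad(\alpha/\rho(u_1))^{1/2}\,v .
\]
The periods vary on the scale $|u_1|$, which in these coordinates is $\gtrsim|u_1|^\beta$. Hence $\omega_0$ converges smoothly to the Euclidean form on the unit ball as $|u_1|\to\infty$.

Savin's small perturbation theorem \cite{Sav} concerns elliptic equations which are smooth and uniformly elliptic near the solution $0$. It gives a uniform interior $C^2$ bound for solutions with sufficiently small supremum. By Lemma~\ref{lem:decay} it applies to $(\omega_0+i\partial\db\varphi)^2=\omega_0^2$. The Evans--Krylov and Schauder estimates then bound all derivatives of $\omega$ on a smaller ball. Now \eqref{eq:linear} is a linear uniformly elliptic equation for $\varphi$ whose coefficients are bounded with all derivatives. Every derivative of $\varphi$ at the center is therefore bounded by a multiple of $\sup|\varphi|$, and Lemma~\ref{lem:decay} finishes the proof.
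\end{proof}

\section{The affine models}\label{sec:affine}

Let $S$ be as in Theorem~\ref{thm:betti}, and let $\tilde S$ be its minimal resolution. The singular points of $S$ and of $(N,I)$ have the same local groups in $SU(2)$, so $\tilde S$ and $\tilde N$ have the same Euler number and first Betti number. The components of $D$ are linearly independent in $H^2(X,\mathbb Q)$. Hence
\[
 e(\tilde S)=12-e(D),\qquad b_1(\tilde S)=0 .
\]
Let $Y$ be a smooth projective compactification of $\tilde S$ by a simple normal crossing divisor $Z$. Let $L$ be the boundary of a regular neighborhood of $Z$.

By Theorem~\ref{thm:dol}, the fundamental group at infinity is $\pi_1(L)=\Z^2\rtimes\Z$, where $\Z$ acts through the monodromy $M_D$ of $D$. By the Poincar\'e conjecture and Waldhausen's theorem \cite{Wal}, $L$ is the corresponding torus bundle. We have $-2\le\tr M_D\le1$. So $b_1(L)=1$, and $L$ determines its monodromy up to inversion and conjugation in $GL_2(\Z)$.

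We use a standard fact on plumbings \cite{Neu}. The boundary of a cycle of spheres with self-intersections $-b_1,\dots,-b_k$ is a torus bundle with monodromy
\begin{equation}\label{eq:mono}
 M=M(b_1)\cdots M(b_k),\qquad M(b)=\begin{pmatrix}0&-1\\1&b\end{pmatrix},
\end{equation}
and the negative of its intersection matrix has determinant $\tr M-2$.

\subsection{The boundary divisor}

\begin{lem}\label{lem:cycle}
We can choose $Y$ so that $Z$ is a cycle of smooth rational curves. Then $Y$ is rational and $Z$ is anticanonical.
\end{lem}

\begin{proof}
Since $b_1(\tilde S)=0$, we have $H^1(Y,\mathcal O)=0$, and the components of $Z$ are linearly independent in cohomology. As $S$ is affine, their span contains a class of positive square. By the Hodge index theorem their intersection matrix is non-degenerate. Thus $b_1(L)$ is twice the sum of their genera plus the first Betti number of the dual graph. It follows that all components are rational, and that $Z$ consists of one cycle $Z_1+\dots+Z_k$ with trees attached. After blowing up nodes we may assume $k\ge3$.

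The tori in $L$ over the nodes of the cycle are non-separating, hence incompressible. As $b_1(L)=1$, they are isotopic to fibers. So they cut $L$ into pieces $L_i\cong T^2\times[0,1]$. The piece $L_i$ consists of a circle bundle over a planar surface in $Z_i$, together with one manifold $L_T$ for each tree $T$ attached to $Z_i$. The circle fiber is essential in $\partial L_i$, and therefore in $L_i$.

The torus $\partial L_T$ bounds in $T^2\times[0,1]$, so it is compressible. It contains an essential circle fiber, so it does not lie in a ball. Hence $L_T$ is a solid torus whose meridian is not the fiber. The circle bundle therefore extends to a Seifert fibration of $L_i$ over an annulus. Since $\pi_1(L_i)$ is abelian, there are no exceptional fibers, so the meridian of $L_T$ meets the fiber once. The link of $T$ is obtained by filling $L_T$ along the fiber. It is therefore $S^3$, and $Z_i$ meets it in an unknot.

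Replace the neighborhood of each tree by a ball, and the part of $Z_i$ inside it by a standard disc. We get a cycle of spheres with the same boundary $L$. Its intersection lattice is the orthogonal complement of the trees in the lattice of $Z$. Since $\tr M_D<2$, the determinant formula shows that this lattice is non-degenerate and not negative definite. By the Hodge index theorem all trees are negative definite. By the theorems of Grauert and Mumford \cite{Mum} they contract to smooth points. The curves $Z_i$ remain smooth, since their links at these points are unknots.

So we may assume that $Z$ is a cycle. Its dualizing sheaf is trivial and $H^1(Y,K_Y)=0$. Hence $K_Y+Z$ has a section without zeros on $Z$. The divisor $Z'$ of this section is a compact curve in $\tilde S$, so it is supported on the exceptional $(-2)$-curves. Then $Z'^2=Z'\cdot(K_Y+Z)=0$, which forces $Z'=0$. Rationality follows from Castelnuovo's criterion.
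\end{proof}

\subsection{Normal forms}

We use the integral affine structure attached to an anticanonical cycle, as in \cite{GHK}. Its monodromy was related to Kodaira's list by Mandel \cite{Man}.

Write $Z_i^2=-b_i$, with indices extended periodically. Starting from an oriented basis $v_0,v_1$ of $\Z^2$, define vectors by
\[
 v_{i-1}+v_{i+1}=b_iv_i .
\]
Lift them to the universal cover of $\R^2\setminus0$, so that consecutive ones differ by a positive angle less than $\pi$. The shift $v_i\mapsto v_{i+k}$ is a lift $\tilde M$ of the matrix \eqref{eq:mono}. The rays through the $v_i$ do not accumulate, because $M$ has no positive real eigenvalue. They form a unimodular fan on the whole cover, invariant under $\tilde M$.

The group of lifts of elements of $SL_2(\Z)$ is the braid group on three strands. Let $\deg$ be its homomorphism to $\Z$ taking the value $12$ on the full positive turn. The quarter turn has degree $3$, and the lift of $M(b)$ occurring above has degree $3-b$. Noether's formula, with $K_Y=-Z$ and $e(Y)=e(\tilde S)+k$, gives
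\begin{equation}\label{eq:deg}
 \deg\tilde M=\sum_i(3-b_i)=12-e(\tilde S)=e(D).
\end{equation}

\begin{lem}\label{lem:normal}
By blowing up nodes of $Z$ and contracting $(-1)$-components of $Z$, we can transform $(b_1,\dots,b_k)$ into the cycle listed for $D$ in Table~\ref{tab}.
\end{lem}

\begin{proof}
Each $M_D$ is conjugate to its inverse by a matrix of determinant $-1$. So $M$ is conjugate in $SL_2(\Z)$ to $M_D$ or $M_D^{-1}$. These two classes have opposite degrees modulo $12$. By \eqref{eq:deg}, the class of $M$ is therefore determined by $D$ when $e(D)\neq6$. When $e(D)=6$ we have $M=-1$. Two lifts of $M$ differ by a number of full turns, so \eqref{eq:deg} also determines the conjugacy class of $\tilde M$.

The cycle in the table satisfies $\sum(3-b_i)=e(D)$ as well. To find its monodromy, note that $M(1)^3=(M(1)M(2))^2=-1$, and that $M(2)$ is a primitive unipotent matrix. For $D_{4-\nu}$ the monodromy is thus $-M(2)^\nu$. For $E_8,E_7,E_6,A_2,A_1,A_0$ it has trace $1,0,-1,-1,0,1$, respectively. In each case it is conjugate to $M_D^{\pm1}$.

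Hence $Z$ and the listed cycle define two unimodular fans invariant under the same $\tilde M$. They have a common invariant unimodular refinement, which arises from either fan by repeatedly inserting the sum of two adjacent vectors. Inserting such a sum corresponds to blowing up a node, and removing it to contracting a $(-1)$-component.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
Take $(Y,Z)$ as provided by Lemmas~\ref{lem:cycle} and~\ref{lem:normal}.

For the types $E_8,E_7,E_6$, contract one $(-1)$-component of $Z$. The other component becomes a nodal anticanonical curve of self-intersection $1,2,3$, respectively. For the remaining types, $Z$ consists of three $(-1)$-curves joined by chains of $(-2)$-curves, so it is nef with $Z^2=3$.

In all cases $-K_Y$ is nef and big. The anticanonical model of $Y$ is a del Pezzo surface of degree $Z^2$, obtained by contracting the $(-2)$-components of $Z$ and the compact curves of $\tilde S$. The complement of the image of $Z$ is therefore $S$. In the types $D_i$ and $A_i$ the model is a cubic surface. The three $(-1)$-curves become the lines of a triangle, and the chains become the singular points at its vertices listed in Table~\ref{tab}.
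\end{proof}

\end{document}
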